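\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsfonts}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Fact}{Fact}[section]
\newtheorem{Corollary}{Corollary}[section]

\title[The second eigenvalue in spheres and projective spaces]
{A second eigenvalue bound for domains in spheres and projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a sphere or a real, complex, quaternionic or Cayley projective space. For a domain $\Omega\subset M$, let $B_R$
be the geodesic ball with the same first Dirichlet eigenvalue. We prove the Payne-P\'olya-Weinberger inequality
$\lambda_2(\Omega)\le\lambda_2(B_R)$ whenever $R$ is at most half the diameter of $M$. Nothing else is assumed about
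$\Omega$, and a non-negative potential may be added.

We also show that the inequality fails for large $R$ in each of these spaces, and that one half is the largest fraction of
the diameter that works in all dimensions. For the sphere this answers the question of Ashbaugh and Benguria whether
their hemisphere condition can be dropped from this inequality.

Finally we confirm their conjecture that $\lambda_2/\lambda_1$ increases with the radius for spherical caps of every size.
\end{abstract}
\maketitle

\section{Introduction}

Payne, P\'olya and Weinberger (PPW) conjectured \cite{PPW}, and Ashbaugh and Benguria proved \cite{AB92}, that balls
maximize the ratio of the first two Dirichlet eigenvalues among bounded Euclidean domains. In a problem without scaling
invariance one has to fix the size of the ball, and the natural form of the result is
\begin{equation}\label{EqPPW}
\lambda_2(\Omega)\le\lambda_2(B_R)\qquad\text{if}\qquad\lambda_1(\Omega)=\lambda_1(B_R).
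\end{equation}
Benguria and Linde obtained inequalities of this form for Schr\"odinger operators \cite{BL1} and in real hyperbolic space
\cite{BL2}. Edelen \cite{E} gave gap estimates on manifolds under curvature and isoperimetric assumptions. In the other
rank one symmetric spaces of non-compact type, Xia \cite{X} proved (\ref{EqPPW}) for Hopf-symmetric domains. The symmetry
serves there to provide an isoperimetric inequality, of which a general proof has since been posted by Kalaj \cite{K}.

Much less is known in the compact rank one symmetric spaces. For the sphere $\Sn$, Ashbaugh and Benguria \cite{AB01} proved
(\ref{EqPPW}) for domains contained in a hemisphere. They also showed that $\lambda_2(B_R)/\lambda_1(B_R)$ increases for
$R\le\pi/2$, and deduced a comparison with the cap of equal volume. In the introduction of \cite{AB01} they raise the
conjecture that these theorems hold without the hemisphere condition, and report that they know no counterexample. In the
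projective spaces we are not aware of any sharp result, except for domains of $\R P^n$ that lift to a hemisphere. Even for
the simpler Neumann problem, the results in \cite{AS,M} assume that the domain lies in a ball whose radius is a quarter
of the diameter.

The usual proof of (\ref{EqPPW}) multiplies the ground state of $\Omega$ by the quotients of the second and the first
eigenfunctions of $B_R$. The resulting integrals are estimated by rearrangement and by Chiti's comparison theorem. On a
compact space the multipliers have to return to zero at the cut locus, which destroys the monotonicity that rearrangement
needs. In addition, Chiti's theorem depends on the isoperimetric property of balls.

In this paper we prove (\ref{EqPPW}) for arbitrary domains in all spheres and projective spaces, provided that $R$ is at
most half the diameter, and we show that a restriction of this kind is necessary. From \cite{BL1} and its predecessors
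we take the comparison at equal first eigenvalue, the quotient of eigenfunctions, and the study of a Riccati equation on
the zero set of its right hand side. Rearrangement is replaced by an integral identity. Its Euclidean version is due to
Song and Zhang \cite[Proposition 3.2]{SZ}, who extended an estimate of Li, Tang and Zhang \cite{LTZ}; see also \cite{HSZZ}.
Our contribution is the use of this identity on compact spaces, the treatment of the cut locus of a projective space, and
the analysis of large balls.

The results are stated in Section \ref{SecResults}, and Section \ref{SecVolume} discusses the comparison with caps of
equal volume. Sections \ref{SecLemma} to \ref{SecProof3} contain the proofs.

\section{Main Results}\label{SecResults}

Throughout, $M$ is a round sphere or one of the projective spaces $\R P^m$, $\mathbb CP^m$, $\mathbb HP^m$ ($m\ge2$),
$\mathbb OP^2$ with its standard metric. We write $n\ge2$ for its real dimension, $D$ for its diameter and $B_R$ for a
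geodesic ball of radius $R<D$. A domain is a non-empty connected open set $\Omega\subset M$; no regularity is required.
Given a bounded measurable $V\ge0$ on $\Omega$, we denote by $\lambda_i(\Omega,V)$ the eigenvalues of $-\Delta+V$ with form
domain $H^1_0(\Omega)$, and we put $\lambda_i(\Omega)=\lambda_i(\Omega,0)$.

\begin{Theorem}\label{ThmPPW}
Suppose that $\lambda_1(\Omega,V)=\lambda_1(B_R)$ with $R\le D/2$. Then
\begin{equation}\label{EqMain}
\lambda_2(\Omega,V)\le\lambda_2(B_R).
\end{equation}
Equality holds if and only if $V=0$ almost everywhere and $\Omega$ is a ball of radius $R$, up to a set of capacity zero.
\end{Theorem}

The hypothesis only says that $\lambda_1(\Omega,V)\ge\lambda_1(B_{D/2})$. On the unit sphere it reads
$\lambda_1(\Omega,V)\ge n$. It holds for all subdomains of $B_{D/2}$, so Theorem \ref{ThmPPW} contains
\cite[Theorem 1.1]{AB01}. But it also admits domains that contain closed geodesics, or that meet the cut locus of every point.

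The next theorem shows that the hypothesis cannot be omitted, even for $V=0$. Let us say that (\ref{EqPPW}) \emph{fails
near $R$} if there are domains $\Omega_j\subset M$ and radii $R_j\to R$ with
$$\lambda_1(\Omega_j)=\lambda_1(B_{R_j})\qquad\text{and}\qquad\lambda_2(\Omega_j)>\lambda_2(B_{R_j}).$$

\begin{Theorem}\label{ThmSharp}
The following statements hold.
\begin{enumerate}
\item[a)] In every space $M$, inequality (\ref{EqPPW}) fails near each $R<D$ that is sufficiently close to $D$.
\item[b)] For every $\rho\in(1/2,1)$ there is an $n_0$ such that (\ref{EqPPW}) fails near $R=\rho D$ in every space $M$ of
dimension $n\ge n_0$.
\end{enumerate}
\end{Theorem}

By a), the unrestricted version of \cite[Theorem 1.1]{AB01} is false in every dimension. By b), the factor $1/2$ in Theorem
\ref{ThmPPW} is optimal in each of the four infinite families of spaces. We do not determine the largest admissible
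radius in an individual space.

\section{Connection to the comparison at equal volume}\label{SecVolume}

Let $\Sn$ be the unit sphere. For a domain with $|\Omega|<|\Sn|$, let $\Omega^\star$ be a cap of the same volume. The
Faber-Krahn inequality on the sphere \cite{S} states that $\lambda_1(\Omega)\ge\lambda_1(\Omega^\star)$. Hence the ball in
(\ref{EqPPW}) is not larger than $\Omega^\star$. To pass from one to the other we need to know how the eigenvalue ratio of
a cap depends on its radius.

\begin{Theorem}\label{ThmMono}
For caps in $\Sn$, $n\ge2$, the ratio $\lambda_2(B_R)/\lambda_1(B_R)$ is strictly increasing on the whole interval
$0<R<\pi$.
\end{Theorem}

For $R\le\pi/2$ this is \cite[Theorem 1.3]{AB01}. The full range is part of the conjecture mentioned above, and it is
announced in \cite{AB01} for $n=2$ and $n=3$. Theorems \ref{ThmPPW} and \ref{ThmMono} together give

\begin{Corollary}\label{CorVolume}
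Let $\Omega\subset\Sn$ be a domain with $|\Omega|<|\Sn|$ and $\lambda_1(\Omega)\ge n$. Then
\begin{equation}\label{EqVolume}
\frac{\lambda_2(\Omega)}{\lambda_1(\Omega)}\le\frac{\lambda_2(\Omega^\star)}{\lambda_1(\Omega^\star)},
\end{equation}
with equality only if $\Omega$ is a cap, up to a set of capacity zero. In particular, (\ref{EqVolume}) holds for every
domain with $|\Omega|\le|\Sn|/2$.
\end{Corollary}

The last sentence follows from the Faber-Krahn inequality, since the first eigenvalue of a hemisphere is $n$. One part of
the conjecture in \cite{AB01} is not decided here, namely (\ref{EqVolume}) for domains with $\lambda_1(\Omega)<n$. The domains
of Theorem \ref{ThmSharp} do not contradict it: they fill almost the whole sphere, so the right hand side is very large
for them.

\section{A monotonicity lemma}\label{SecLemma}

From here until the end of Section \ref{SecProof2} we scale the metric so that $D=\pi/2$. We put $k=1,2,4,8$ for the real,
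complex, quaternionic and Cayley projective spaces, so that $n\ge2k$ in these cases. For the sphere we put $k=n$.

We recall the description of $M$ in polar coordinates $x=\exp_p(r\theta)$, where $0<r<\pi/2$ and
$\theta\in\mathbb S^{n-1}\subset T_pM$; see \cite[Chapter 3]{B}. The cut locus of $p$ is the null set $\{r=\pi/2\}$. The metric
on a geodesic sphere arises from that of $\mathbb S^{n-1}$ by multiplying lengths by $\sin r\cos r$ along the Hopf fibres,
which are great spheres of dimension $k-1$, and by $\sin r$ orthogonally to them. The volume element is
$\Theta(r)\di r\di\theta$ with $\Theta=\sin^{n-1}r\,\cos^{k-1}r$, and
$$\Delta=\partial_r^2+h\,\partial_r+\frac{\Delta_S}{\sin^2r}+\frac{\Delta_F}{\cos^2r},\qquad h=\frac{\Theta'}{\Theta}.$$
Here $\Delta_S$ is the Laplacian of $\mathbb S^{n-1}$ and $\Delta_F$ is the Laplacian along the fibres. The components
$\theta_1,\dots,\theta_n$ of $\theta$ therefore satisfy
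\begin{equation}\label{EqW}
-\Delta\theta_i=W\theta_i,\quad\sum_i|\nabla\theta_i|^2=W,\quad W:=-h'=\frac{n-1}{\sin^2r}+\frac{k-1}{\cos^2r}.
\end{equation}
The first non-zero eigenvalue of $M$ is $\sigma=2(n+k)$, and a direct computation gives
\begin{equation}\label{EqCos}
-\Delta\cos2r=\sigma\cos2r+2(n-k).
\end{equation}
Differentiating in $r$, we see that $s(r)=\sin2r$ solves
\begin{equation}\label{EqS}
-s''-hs'+Ws=\sigma s.
\end{equation}

For $0<R<\pi/2$, let $\lambda=\lambda(R)$ and $\mu=\mu(R)$ be the lowest eigenvalues of
\begin{equation}\label{EqODE}
-z_1''-hz_1'=\lambda z_1,\qquad-z_2''-hz_2'+Wz_2=\mu z_2
\end{equation}
on $(0,R)$, with $z_i$ regular at the origin and $z_i(R)=0$. Both are continuous and strictly decreasing in $R$. We have
$\lambda=\lambda_1(B_R)$. The functions $z_2\theta_i$ are eigenfunctions of $B_R$ orthogonal to $z_1$, so
$\mu\ge\lambda_2(B_R)$. We take $z_1$ and $z_2$ positive on $(0,R)$ with $z_1'(R)=z_2'(R)$. Note that
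\begin{equation}\label{EqFlux}
-\Theta(r)z_1'(r)=\lambda\int_0^rz_1\Theta\di t>0.
\end{equation}
Now set
$$E=\mu-\lambda,\qquad g=z_2/z_1 .$$
The function $g$ is smooth on $[0,R]$. Since (\ref{EqODE}) gives $z_1''(R)=z_2''(R)$, we have
\begin{equation}\label{EqBoundary}
g(0)=0,\qquad g(R)=1,\qquad g'(R)=0.
\end{equation}
From (\ref{EqS}) and (\ref{EqODE}) we obtain the two Wronskian identities
\begin{align}
(\Theta z_1^2g')'&=\Theta z_1^2\,g\,(W-E),\label{EqWr1}\\
\bigl(\Theta z_1^2(sg'-gs')\bigr)'&=\Theta z_1^2\,s\,g\,\Bigl(\sigma-E-2\,\frac{z_1's'}{z_1s}\Bigr).\label{EqWr2}
\end{align}
In both, the expression being differentiated on the left vanishes at $r=0$ and at $r=R$.

\begin{Lemma}[Monotonicity of $g$ and size of the gap]\label{LemMono}
Let $R\le\pi/4$. Then
\begin{enumerate}
\item[a)] $\mu=\lambda_2(B_R)$ (on the sphere this holds for all $R<\pi/2$),
\item[b)] $g$ is strictly increasing on $[0,R]$, and $W<E$ on $[R,\pi/4]$,
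\item[c)] $E\ge\sigma+8$.
\end{enumerate}
\end{Lemma}

\begin{proof}
a) The Laplacian on $B_R$ preserves the radial functions and the functions with mean zero on every geodesic sphere about
the center. We treat these two classes separately.

A second radial eigenfunction $y$, with eigenvalue $\tau$, vanishes at $R$ and at an interior point. So $y'(r_1)=0$ for
some $0<r_1<R$. The derivative $y'$ vanishes at the origin and solves the second equation in (\ref{EqODE}) with $\tau$ in place
of $\mu$. Hence $\tau\ge\mu(r_1)>\mu(R)$.

The angular part of $-\Delta$ acts on linear functions of $\theta$ as multiplication by $W$. On functions orthogonal to the
constant and linear ones it is at least $2n/\sin^2r$, which exceeds $W$ for $r\le\pi/4$. So it is at least $W$ on all
functions of mean zero. On the sphere this is true for every $r$, because $\Delta_F=\Delta_S$. For $f$ in the second class
we conclude that
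$$\int|\nabla f|^2\ge\int\bigl((\partial_rf)^2+Wf^2\bigr)\ge\mu\int f^2 .$$

b) Since $k\le n$, the function $W$ is strictly decreasing on $(0,\pi/4]$. The right hand side of (\ref{EqWr1}) has integral
zero. Thus $W-E$ changes sign inside $(0,R)$, exactly once and from positive to negative. It follows that
$\Theta z_1^2g'>0$ on $(0,R)$ and that $W<E$ on $[R,\pi/4]$.

c) We first bound the logarithmic derivative of $z_1$.

\begin{Fact}\label{FactTan}
On $(0,R)$ we have $-z_1'/z_1\ge2\tan2r$.
\end{Fact}

\begin{proof}
We have to show that $F=\Theta\,(z_1'\cos2r+2z_1\sin2r)$ is not positive. By (\ref{EqCos}),
$$F'=\Theta z_1\cos2r\,\Bigl(\sigma+\frac{2(n-k)}{\cos2r}-\lambda\Bigr).$$
The last factor is non-decreasing on $(0,R)$, so $F'$ can change sign only from negative to positive. Hence $F$ takes its
maximum at an endpoint. But $F(0)=0$ and $F(R)=\Theta(R)z_1'(R)\cos2R\le0$.
\end{proof}

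Since $s'/s=2\cot2r$, Fact \ref{FactTan} shows that the last factor in (\ref{EqWr2}) is at least $\sigma-E+8$. The right hand
side of (\ref{EqWr2}) has integral zero, so $\sigma-E+8\le0$.
\end{proof}

\section{Proof of Theorem \ref{ThmPPW}}\label{SecProof}

Let $u$ be the positive normalized ground state of $-\Delta+V$ on $\Omega$, extended by zero, and write
$\av f=\int_Mfu^2$. We shall assume throughout this section that $R\le\pi/4$ and
\begin{equation}\label{EqAssume}
\lambda_1(\Omega,V)=\lambda,\qquad\lambda_2(\Omega,V)\ge\mu,
\end{equation}
and show that $V=0$ and $\Omega$ is a ball of radius $R$ up to a set of capacity zero. By Lemma \ref{LemMono} a), this proves
both the inequality and the statement about equality.

For a Lipschitz function $P$ on $M$ we may use $(P-\av P)u$ as a trial function for $\lambda_2(\Omega,V)$. Together with
(\ref{EqAssume}) and the equation for $u$, this gives the gap inequality
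\begin{equation}\label{EqGap}
E\,\bigl(\av{P^2}-\av P^2\bigr)\le\av{|\nabla P|^2}.
\end{equation}
We use Weinberger's center of mass argument \cite{W} in the following form.

\begin{Fact}\label{FactCenter}
Let $\varphi$ be Lipschitz on $[0,\pi/2]$ with $\varphi(0)=\varphi(\pi/2)=0$, and put $\Phi(r)=\int_r^{\pi/2}\varphi\di t$. If
$p\in M$ maximizes $\av{\Phi(d(p,\cdot))}$, then with $r=d(p,\cdot)$ we have
$$E\,\av{\varphi(r)^2}\le\av{\varphi'(r)^2+W(r)\varphi(r)^2}.$$
\end{Fact}

\begin{proof}
The functions $P_i=\varphi(r)\theta_i$ extend continuously by zero to $p$ and to the cut locus. By (\ref{EqW}),
$\sum_i|\nabla P_i|^2=\varphi'^2+W\varphi^2$. This is bounded, so the $P_i$ are Lipschitz on $M$. The function
$\Phi(d(\cdot,x))$ is Lipschitz uniformly in $x$, and for almost every $x$ it is differentiable at $p$ with gradient
$\varphi(r)\theta$. Differentiating under the integral at the maximum gives $\av{P_i}=0$. Now sum (\ref{EqGap}) over $i$.
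\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPPW}]
We extend $g$ to $[0,\pi/2]$. On $[R,\pi/4]$ we put $g=1$, and for $r\ge\pi/4$ we put
$$g(r)=\begin{cases}g(\pi/2-r)&\text{if $M$ is a sphere,}\\ \sin2r&\text{if $M$ is a projective space.}\end{cases}$$
The reflection in the first case is the one used in \cite{AB01}. In both cases $0\le g\le1$. Let
$$A=g'^2+Wg^2,\qquad G(r)=\int_r^{\pi/2}g\di t .$$
We choose a point $p$ at which $\av{G(d(p,\cdot))}$ attains its global maximum, and we set $r=d(p,\cdot)$. By Fact
\ref{FactCenter},
\begin{equation}\label{EqSum}
0\le\av{A-Eg^2}.
\end{equation}
For any $q\in M$ define
$$I(q)=\int_{B_{\pi/4}(q)}(A-Eg^2)(d(q,x))\,u(x)^2\di x .$$
Lemma \ref{LemComparison} below states that $I(q)\le0$, and that $I(q)=0$ only if $u$ is a multiple of $z_1(d(q,\cdot))$ on
$B_R(q)$ and vanishes on the rest of $B_{\pi/4}(q)$.

\emph{Case 1: $M$ is a sphere.} Both $g$ and $W$ are symmetric about $\pi/4$. Hence (\ref{EqSum}) says that
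$0\le I(p)+I(-p)$, where $-p$ is the antipode. So $I(p)=I(-p)=0$.

\emph{Case 2: $M$ is a projective space.} Now $A-Eg^2$ is positive near the cut locus, and there is no second ball to
absorb this contribution. We compensate for it with one more trial function,
$$\chi=\max(-\cos2r,0).$$
On $\{r>\pi/4\}$ we have $g^2+\chi^2=1$ and
$$A+|\nabla\chi|^2=4+W\sin^22r=\sigma-2(n-k)\chi .$$
Let $a=\av\chi$, and let $m$ be the integral of $u^2$ over $\{r>\pi/4\}$, so that $0\le a\le m$. We add (\ref{EqGap}) for
$P=\chi$ to (\ref{EqSum}) and use $E>\sigma$. This yields
\begin{align}
0&\le I(p)+(\sigma-E)m-2(n-k)a+Ea^2\nonumber\\
&\le I(p)-a\,\bigl(E(1-a)-4k\bigr).\label{EqDichotomy}
\end{align}
So either $a=0$, or $a\ge1-4k/E$. The second alternative means that much of the mass of $u^2$ lies far from $p$. It is
excluded by Lemma \ref{LemConcentration} below, which gives $a\le2/\sqrt E$. Indeed, Lemma \ref{LemMono} c) and $n\ge2k$ imply
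$E\ge6k+8$, and therefore
$$E(1-a)-4k\ge E-2\sqrt E-\frac23(E-8)=\frac{(\sqrt E-3)^2+7}{3}>0 .$$
From (\ref{EqDichotomy}) we now get $a=0$ and $I(p)=0$. In particular $u$ vanishes on $\{r>\pi/4\}$.

In either case $u$ agrees almost everywhere with a combination of the ground states of at most two disjoint open balls of
radius $R$. Since $u$ is continuous and positive on the connected set $\Omega$, this set lies in one of the balls, say $B$, and
$u$ is the ground state of $B$. For $\psi\in C_c^\infty(B)$ the function $\psi/z_1$ is smooth, so that $(\psi/z_1)u$, and hence
$\psi$, belongs to $H^1_0(\Omega)$. Thus $H^1_0(\Omega)=H^1_0(B)$, which means that $B\setminus\Omega$ has capacity zero.
Finally $\lambda=\int|\nabla u|^2+\av V=\lambda+\av V$, so $V=0$ almost everywhere.
\end{proof}

It remains to prove the two lemmas. The first takes the place of Chiti's theorem. The identity (\ref{EqIdentity}) in its
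proof is the analogue, on a ball of $M$, of the Euclidean identity in \cite[Proposition 3.2]{SZ}.

\begin{Lemma}[Comparison on a ball]\label{LemComparison}
For every $q\in M$ we have $I(q)\le0$. If $I(q)=0$, then $u$ is a constant multiple of $z_1(d(q,\cdot))$ on $B_R(q)$ and $u=0$
almost everywhere on $B_{\pi/4}(q)\setminus B_R(q)$.
\end{Lemma}

\begin{proof}
In this proof $r=d(q,\cdot)$ and $B=B_R(q)$. For $R<r<\pi/4$ we have $A-Eg^2=W-E<0$ by Lemma \ref{LemMono} b). So we only need
to treat the integral over $B$. Consider the quadratic form
$$Q(v)=\int_B\Bigl(|\nabla v|^2-\lambda v^2-|\nabla(gv)|^2-(W-\mu)g^2v^2\Bigr).$$
It is continuous on $H^1(M)$, because $g'$ and $Wg^2$ are bounded. Let $v$ be smooth on $M$, and put $f=v/z_1$ on $B$. Then
$gv=z_2f$, and by (\ref{EqODE}) we have for $0<r<R$
\begin{align*}
|\nabla v|^2-\lambda v^2&=z_1^2|\nabla f|^2+\operatorname{div}(f^2z_1\nabla z_1),\\
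|\nabla(gv)|^2+(W-\mu)g^2v^2&=z_2^2|\nabla f|^2+\operatorname{div}(f^2z_2\nabla z_2).
\end{align*}
We integrate the difference over $\{\epsilon<r<R-\epsilon\}$. The boundary terms are integrals of
$\frac12f^2(z_1^2-z_2^2)'$. The inner one is $O(\epsilon^{n-1})$. By (\ref{EqBoundary}), the function
$z_1^2-z_2^2=z_1^2(1-g^2)$ vanishes at least to fourth order at $R$, while $f^2=O(\epsilon^{-2})$ on $\{r=R-\epsilon\}$. So the
outer term is $O(\epsilon)$, and
\begin{equation}\label{EqIdentity}
Q(v)=\int_B(1-g^2)\,z_1^2\,|\nabla(v/z_1)|^2 .
\end{equation}
By approximation and Fatou's lemma, (\ref{EqIdentity}) holds with ``$\ge$'' for $v=u$. Since $g<1$ in $B$, we have $Q(u)\ge0$,
with equality only if $u/z_1$ is constant in $B$.

Now let $w=1-g^2$ in $B$ and $w=0$ elsewhere. This function is Lipschitz and non-negative, so we may test the equation for
$u$ with $wu$. Using $\nabla u\cdot\nabla(g^2u)=|\nabla(gu)|^2-g'^2u^2$, we find
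$$-\av{Vw}=\int_B\bigl(\nabla u\cdot\nabla(wu)-\lambda wu^2\bigr)=Q(u)+\int_B(A-Eg^2)u^2 .$$
Hence $\int_B(A-Eg^2)u^2\le-Q(u)$, and the lemma follows.
\end{proof}

The second lemma is the only place where it matters that $p$ is a global maximum and not merely a critical point.

\begin{Lemma}[Concentration]\label{LemConcentration}
In Case 2 we have $a\le2/\sqrt E$.
\end{Lemma}

\begin{proof}
We first show, with the first eigenfunctions of $M$ as trial functions, that a gap larger than $\sigma$ forces $u^2$ to
concentrate around some point.

\begin{Fact}\label{FactHalf}
There is a point $q\in M$ with $\av{\cos^2d(q,\cdot)}>1/2$.
\end{Fact}

\begin{proof}
Let $q$ maximize this quantity, call the maximum $c$, and put $t=d(q,\cdot)$. By (\ref{EqCos}), the mean of $\cos^2d(\cdot,x)$ over
$M$ is $k/(n+k)$ for every $x$. Fubini's theorem therefore gives
$$\frac k{n+k}\le c<1 .$$
Let $S=\av{\sin^22t}$. By Fact \ref{FactCenter} with $\varphi(t)=\sin2t$ and $\Phi(t)=\cos^2t$,
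$$ES\le4-4S+4(n-1)c+4(k-1)(1-c).$$
Since $\av{\cos^4t}=c-S/4$, inequality (\ref{EqGap}) with $P=\cos^2t$ reads
$$E\,(c-S/4-c^2)\le S .$$
Taken together, these two estimates say that
$$4Ec(1-c)\le(E+4)S\le4\bigl(nc+k(1-c)\bigr).$$
Because $E>2(n+k)$, it follows that
$$0<nc+k(1-c)-2(n+k)c(1-c)=(2c-1)\bigl((n+k)c-k\bigr).$$
The second factor is non-negative, so $c>1/2$.
\end{proof}

Next, let $f$ be a Lipschitz function with $|\nabla f|\le1$. By the Cauchy-Schwarz inequality and (\ref{EqGap}),
$$\bigl\langle(\av f-f)_+\bigr\rangle=\frac12\bigl\langle|f-\av f|\bigr\rangle\le\frac1{2\sqrt E}.$$
As $\min(f,\frac12)\ge\min(\av f,\frac12)-(\av f-f)_+$, we obtain
\begin{equation}\label{EqTrunc}
\bigl\langle\min(f,\tfrac12)\bigr\rangle\ge\min\bigl(\av f,\tfrac12\bigr)-\frac1{2\sqrt E}.
\end{equation}
The function $G(t)$ equals $\cos^2t$ for $t\ge\pi/4$ and is at least $1/2$ for $t\le\pi/4$. Thus
$\min(G(t),\frac12)=\min(\cos^2t,\frac12)$ for all $t$. We apply (\ref{EqTrunc}) to $f=\cos^2d(q,\cdot)$, with $q$ from Fact
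\ref{FactHalf}. By the choice of $p$,
$$\av{G(d(p,\cdot))}\ge\av{G(d(q,\cdot))}\ge\frac12-\frac1{2\sqrt E}.$$
Then we apply (\ref{EqTrunc}) to $f=G(d(p,\cdot))$, for which $|\nabla f|=g\le1$ and $\min(f,\frac12)=\frac12(1-\chi)$. The result is
$$\frac{1-a}2\ge\frac12-\frac1{\sqrt E},$$
as claimed.
\end{proof}

\section{Proof of Theorem \ref{ThmSharp}}\label{SecProof2}

The idea is to compare the ball with a constant potential on all of $M$, whose gap is $\sigma$. Such a potential can be
imitated by many small holes. This is the `crushed ice' effect \cite{RT}. The following statement is a consequence of the
theorem of Chavel and Feldman \cite{CF}, in which the centers of the holes are chosen at random: \emph{for a closed Riemannian
manifold $M$ of dimension at least two and any $c>0$, there are open sets $\Omega_j$, each the complement of finitely many small
closed balls, such that for every $i$ the eigenvalue $\lambda_i(\Omega_j)$ converges to the $i$th eigenvalue of $-\Delta+c$ on $M$.}

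\begin{Fact}\label{FactFail}
If $E(R)<\sigma$, then (\ref{EqPPW}) fails near $R$.
\end{Fact}

\begin{proof}
Take $c=\lambda(R)$. If $\Omega_j$ is not connected, replace it by a component with the same first eigenvalue; this does not
lower $\lambda_2$. For large $j$ we have $\lambda_1(\Omega_j)=\lambda(R_j)$ with $R_j\to R$. Moreover,
$$\liminf_j\lambda_2(\Omega_j)\ge\lambda(R)+\sigma>\mu(R)=\lim_j\mu(R_j),$$
and $\mu(R_j)\ge\lambda_2(B_{R_j})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSharp}]
We verify that $E<\sigma$ in each case. Normalize $z=z_1$ by $z(0)=1$, so that $0\le z\le1$. Using $sz$ as a trial function for
$\mu$ and integrating by parts with (\ref{EqS}), we get
$$(E-\sigma)\int_0^Rs^2z^2\Theta\di r\le-2\int_0^R\Theta zz'\sin4r\di r .$$
In view of (\ref{EqFlux}), it is thus sufficient to show that
\begin{equation}\label{EqN}
N:=\int_0^Rz(r)J(r)\sin4r\di r<0,\qquad J(r):=\frac{\int_0^rz\Theta\di t}{\int_0^{\pi/2}\Theta\di t}.
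\end{equation}
We have $0\le J\le1$, and (\ref{EqFlux}) also gives
\begin{equation}\label{EqSlope}
|z'(r)|\le\frac\lambda{\Theta(r)}\int_0^r\Theta\di t .
\end{equation}

a) Let $R\to\pi/2$. If $k=1$, the equations (\ref{EqODE}) are those of a cap in the unit sphere. So $\lambda\to n$ and
$\mu\to2n+2$, the values for the hemisphere, and $E\to n+2<\sigma$.

If $k\ge2$, the cut locus has codimension $k$ and hence capacity zero, so $\lambda\to0$. By (\ref{EqSlope}), $z\to1$ locally
uniformly on $[0,\pi/2)$. Hence $J$ tends to a strictly increasing function $J_0$, and by dominated convergence
$$N\to\int_0^{\pi/4}\bigl(J_0(r)-J_0(r+\pi/4)\bigr)\sin4r\di r<0 .$$

b) Fix $R\in(\pi/4,\pi/2)$ and let $n\to\infty$. Choose any $r_1,r_2$ with $\pi/4<r_1<r_2<R$.

For the sphere, $\Theta$ is proportional to $\sin^{n-1}2r$. A trial function that equals one on $[0,r_2]$ and decreases linearly
to zero on $[r_2,R]$ gives $\lambda\le C\sqrt n\,\sin^{n-1}2r_2$, with $C$ independent of $n$. By (\ref{EqSlope}),
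$$\max_{[0,r_1]}|z'|\le\frac{\pi\lambda}{2\sin^{n-1}2r_1}\to0 .$$
As $r_1$ is arbitrary, $z\to1$ on $[0,R)$. The measure $\Theta\di r$ concentrates at $\pi/4$, so $J\to0$ on $(0,\pi/4)$ and
$J\to1$ on $(\pi/4,R)$. Hence $N\to\int_{\pi/4}^R\sin4r\di r<0$.

For the projective spaces $k$ is bounded, and we estimate $E$ directly. Let $v$ be the multiple of $\Theta^{1/2}z$ that is
normalized in $L^2(0,R)$. It is the ground state of
$$-\frac{\di^2}{\di r^2}+\frac{(n-1)(n-3)}{4\sin^2r}+\frac{(k-1)(k-3)}{4\cos^2r},$$
where we have dropped an additive constant. The last term is bounded on $(0,R)$ independently of $n$. Comparing the energy
of $v$ with that of a fixed trial function supported in $(r_1,R)$, we find
$$\int_0^R\frac{v^2}{\sin^2r}\di r\le\frac1{\sin^2r_1}+O(n^{-2}).$$
For $n\ge3$ the function $z$ is admissible as a trial function for $\mu$. Therefore
$$E\le\int_0^RWv^2\di r\le\frac n{\sin^2r_1}+O(1).$$
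Since $\sin^2r_1>1/2$, this is less than $2n<\sigma$ for large $n$.
\end{proof}

\section{Proof of Theorem \ref{ThmMono}}\label{SecProof3}

We now work on the unit sphere, where
$$\Theta=\sin^{n-1}r,\qquad W=\frac{n-1}{\sin^2r},\qquad s=\sin r,\qquad\sigma=n .$$
With these values, (\ref{EqS})--(\ref{EqWr2}) hold for $0<R<\pi$. By Lemma \ref{LemMono}, $\mu=\lambda_2(B_R)$ for all $R$, and $g$ is
increasing if $R\le\pi/2$. For larger caps we use the following substitute.

\begin{Lemma}\label{LemLarge}
If $\pi/2<R<\pi$, then $g(r)/\sin r$ is strictly increasing on $(0,R)$.
\end{Lemma}

\begin{proof}
Let $y=-z_1'/z_1>0$ and $\eta=y\cot r$. The last factor in (\ref{EqWr2}) equals $n-E+2\eta$. Suppose we know that $\eta$ is
strictly decreasing. As the right hand side of (\ref{EqWr2}) has integral zero, it then changes sign exactly once, from positive
to negative. So $sg'-gs'>0$ on $(0,R)$, which is the claim.

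To study $\eta$ we use the Riccati equation
$$y'=\lambda+y^2-(n-1)\,y\cot r .$$
On $[\pi/2,R)$ it gives $y'>0$, and so $\eta'=y'\cot r-y/\sin^2r<0$. On $(0,\pi/2)$ it becomes
$$\eta'=T\cot r,\qquad T:=\lambda-n\eta-\eta(1-\eta)\tan^2r,\qquad\eta(0)=\frac\lambda n .$$
Since $R>\pi/2$, we have $\lambda<n$. Hence
$$\bigl(\Theta(z_1'\cos r+z_1\sin r)\bigr)'=(n-\lambda)\,\Theta z_1\cos r>0$$
on $(0,\pi/2)$, and it follows that $0<\eta<1$ there. At a zero of $T$ we have $\eta'=0$, and therefore
$$T'=-\eta(1-\eta)\,(\tan^2r)'<0 .$$
Consequently, if $T(r_0)\ge0$ for some $r_0\in(0,\pi/2)$, then $T>0$ on all of $(0,r_0)$. In that case $\eta>\lambda/n$ on
$(0,r_0)$, and the definition of $T$ gives $T<0$, a contradiction. So $\eta'<0$ on $(0,\pi/2)$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMono}]
Write $\Lambda_1=\lambda$ and $\Lambda_2=\mu$. Let $v_i$ be the multiple of $\Theta^{1/2}z_i$ that is normalized in $L^2(0,R)$, and put
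$$m_i=\int_0^Rv_i^2\cos r\di r .$$
With $\alpha_1=(n-1)/2$ and $\alpha_2=(n+1)/2$, the equations (\ref{EqODE}) take the form
$$v_i''+U_iv_i=0,\qquad U_i=\Lambda_i+\frac{(n-1)^2}4-\frac{\alpha_i(\alpha_i-1)}{\sin^2r}.$$
We use the Rellich-Pohozaev identity for the conformal field $\sin r\,\partial_r$. The function
$$H_i=\bigl(v_i'^2+U_iv_i^2-\tfrac12v_i^2\bigr)\sin r-v_iv_i'\cos r$$
satisfies $H_i'=2(\Lambda_i+b)\,v_i^2\cos r$, where $b=n(n-2)/4\ge0$. Near the origin $v_i$ is a multiple of
$r^{\alpha_i}(1+O(r^2))$. The terms of order $r^{2\alpha_i-1}$ in $H_i$ cancel, so $H_i(0)=0$. Hadamard's formula
$\di\Lambda_i/\!\di R=-v_i'(R)^2$ now gives
$$-\sin R\;\frac{\di\Lambda_i}{\di R}=H_i(R)=2(\Lambda_i+b)\,m_i .$$
In particular $m_i>0$, and
$$\frac{\sin R}2\;\frac{\di}{\di R}\log\frac\mu\lambda=\Bigl(1+\frac b\lambda\Bigr)m_1-\Bigl(1+\frac b\mu\Bigr)m_2 .$$
Since $\lambda<\mu$, it is enough to prove that $m_2<m_1$.

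Let $[f]=\int_0^Rfv_1^2\di r$, so that $m_1=[\cos r]$ and $m_2=[g^2\cos r]/[g^2]$. If $R\le\pi/2$, then $g$ is strictly
increasing, and $m_2<m_1$ by Chebyshev's integral inequality. If $R>\pi/2$, the same inequality and Lemma \ref{LemLarge} give
$$m_2<\frac{[\sin^2r\cos r]}{[\sin^2r]} .$$
The right hand side is at most $m_1$ if and only if
\begin{equation}\label{EqCheb}
[\cos^3r]\ge[\cos^2r]\,[\cos r].
\end{equation}
To prove this we extend $z_1$ by zero to $[0,\pi]$ and fold the interval at $\pi/2$. Let $\omega$ be the probability measure on
$(0,\pi/2)$ proportional to $\bigl(z_1(r)^2+z_1(\pi-r)^2\bigr)\Theta\di r$, and let
$$\beta(r)=\frac{z_1(r)^2-z_1(\pi-r)^2}{z_1(r)^2+z_1(\pi-r)^2}.$$
Then (\ref{EqCheb}) reads
$$\int\cos^2r\cdot\beta\cos r\di\omega\ge\int\cos^2r\di\omega\int\beta\cos r\di\omega .$$
Because $z_1$ is non-increasing, $\beta$ is non-negative and non-increasing on $(0,\pi/2)$. So $\cos^2r$ and $\beta\cos r$ are both
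non-increasing there, and Chebyshev's inequality applies once more.
\end{proof}

\end{document}
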